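\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\bG}{\mathbf G}\newcommand{\bB}{\mathbf B}\newcommand{\bT}{\mathbf T}
\newcommand{\bN}{\mathbf N}\newcommand{\bS}{\mathbf S}\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}\newcommand{\bC}{\mathbf C}
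\newcommand{\tG}{\widetilde{\mathbf G}}
\newcommand{\Xc}{\mathcal X}\newcommand{\Uc}{\mathcal U}\newcommand{\Yc}{\mathcal Y}
\newcommand{\Kc}{\mathcal K}\newcommand{\Oc}{\mathcal O}\newcommand{\Rc}{\mathcal R}
\newcommand{\ee}{\mathbf e}
\newcommand{\df}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Integral points on polarized spherical varieties]
{Iitaka fibrations and integral points on\\ arbitrarily polarized spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count integral points of bounded height on split spherical varieties over $\Q$ with connected Borel stabilizers, in every dimension and for every big polarization. The leading constant is a convergent sum of Tamagawa numbers over the fibers of the Iitaka fibration. This proves a conjecture of Derenthal and Wilsch for these varieties, which include the threefolds treated by them. We also obtain an asymptotic formula when the Clemens complex of the boundary is not a simplex.
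\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Where do most integral points of a variety lie if their size is measured by an arbitrary height? For rational points, Batyrev and Tschinkel \cite{BT98} proposed that they gather on the fibers of an Iitaka fibration. Derenthal and Wilsch \cite[Conj.~1.1]{DW} formulated an analogue for integral points. They proved it for the spherical threefolds $X_n$ that resolve
\[
 \{ad-bc=z^{n+1}\}\subset\PP(1,n,1,n,1),
\]
with two invariant boundaries and one explicit height for each ample class.

Their proof uses the equation of a universal torsor. The aim of this article is to obtain the asymptotic formula from the group action instead. This removes the restrictions on the dimension, the rank of the group, the invariant boundary, the metric, and the integral model.

\subsection{Iitaka fibrations of polarized log varieties}

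A \emph{polarized log variety} $\Xc=(X,D,L,\Uc)$ consists of
\begin{itemize}
\item a smooth, projective, geometrically integral variety $X$ over $\Q$;
\item a reduced divisor $D$ with geometrically strict normal crossings such that $K_X+D$ is not pseudoeffective, with complement $U=X\setminus D$;
\item a big $\Q$-line bundle $L$ with a continuous adelic metric, inducing a height $H$;
\item a product $\Uc=\prod_p\Uc_p$ of compact open sets $\Uc_p\subset U(\Q_p)$ such that, for some model $\mathfrak U$ of $U$, we have $\Uc_p=\mathfrak U(\Z_p)$ for almost all $p$.
\end{itemize}
Rational points lying in $\Uc$ are called \emph{integral}. Let
\[
 a=a(\Xc)=\inf\{t\in\R\mid K_X+D+tL\in\Eff(X)\},
\]
and let $b=b(\Xc)$ be the codimension of the smallest face of $\Eff(X)$ that contains the \emph{adjoint class} $K_X+D+aL$. The section ring of this class defines the Iitaka fibration $\phi\colon X\dashrightarrow W$. If $W$ is a point, then $\Xc$ is \emph{adjoint rigid}.

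The conjecture in \cite{DW} assumes that $L$ and $-K_X-D$ are ample, that the geometric components of $D$ are defined over $\R$ and have a common real point, and that the integral points are not thin. It predicts that, away from thin subsets of $X(\Q)$ and $W(\Q)$, the fibers of $\phi$ are adjoint rigid with the same invariants $a$ and $b$, that the sum $c$ of their leading constants converges, and that the number of integral points of height at most $B$ is asymptotic to $cB^a(\log B)^{b-1}$.

\subsection{Integral points on spherical varieties}

Let $\bG$ be a split connected reductive group over $\Q$, and let $\bB=\bT\bN$ be a Borel subgroup. A $\bG$-variety $X$ is \emph{spherical} if it has an open $\bB$-orbit $X^\circ$; we write $X^\bullet$ for the open $\bG$-orbit. We call $\Xc$ \emph{admissible} if $X$ is spherical, $D$ is $\bG$-stable, and
\begin{itemize}
\item[(S)] $X$ is split: the components of $X\setminus X^\circ$ are geometrically integral;
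\item[(C)] the stabilizers in $\bB$ of the points of $X^\circ$ are connected.
\end{itemize}
These two conditions hold for split toric varieties, for biequivariant compactifications of split reductive groups, and for all equivariant compactifications of spaces such as $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$, $\mathrm{GL}_{m+n}/(\mathrm{GL}_m\times\mathrm{GL}_n)$, and $(\mathrm{GL}_{n+1}\times\mathrm{GL}_n)/\mathrm{GL}_n$. They hold for $X_n$ with $\bG=(\mathrm{SL}_2\times\Gm)/\mu_2$, whose Borel subgroup acts freely on $X_n^\circ$.

If $\Xc$ is admissible, then $W$ is spherical. Over each $t\in W^\bullet(\Q)$, a resolution of $\phi$ has a fiber $\Xc_t=(X_t,D_t,L_t,\Uc_t)$; see Section~\ref{sec:pol}. Put
\[
 N_\Xc(B)=\#\{x\in X^\bullet(\Q)\cap\Uc\mid H(x)\le B\}.
\]

\begin{theorem}\label{thm:main}
Let $\Xc$ be admissible, and assume that the components of $D$ have a common point. For every $t\in W^\bullet(\Q)$, the fiber $\Xc_t$ is adjoint rigid with $a(\Xc_t)=a$ and $b(\Xc_t)=b$. As $B\to\infty$,
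\[
 N_\Xc(B)=(c(\Xc)+o(1))B^a(\log B)^{b-1},
\]
where
\[
 c(\Xc)=\sum_{t\in W^\bullet(\Q)}\frac{\alpha(\Xc_t)}{a}\,
 \tau_{\Xc_t}(X_t(\R)\times\Uc_t)<\infty.
\]
The term indexed by $t$ is the leading constant for the integral points on $X^\bullet\cap X_t$. It is positive if and only if there is such a point.
\end{theorem}

Thus the conjecture of Derenthal and Wilsch holds for admissible $\Xc$, with closed exceptional sets. The constants $\alpha$ and the Tamagawa measures $\tau$ are given in \eqref{eq:alpha} and \eqref{eq:tau}. The points are equidistributed with respect to these measures (Proposition~\ref{prop:final}).

If the components of $D$ have no common point, the conjecture makes no prediction. In this case one needs a fibration for each maximal face of the Clemens complex, that is, for each maximal set $F$ of components of $D$ that have a common point. Let $D^F$ be the sum of the other components, and let $U_F=X\setminus D^F$. Put
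\[
 a_F=\inf\{t>0\mid (K_X+D+tL)|_{U_F}\in\Eff(U_F)\}.
\]
If $a_F>0$, let $b_F$ be the codimension of the smallest face of $\Eff(U_F)$ containing $(K_X+D+a_FL)|_{U_F}$. Working face by face follows \cite{Wil,San}.

\begin{theorem}\label{thm:faces}
Let $\Xc$ be admissible, and let $(a^*,b^*)$ be the lexicographic maximum of the pairs $(a_F,b_F)$. If $a^*>0$ and $X^\bullet$ contains an integral point, then
\[
 N_\Xc(B)\sim cB^{a^*}(\log B)^{b^*-1}
\]
with $c>0$. The constant is the sum \eqref{eq:faces} over the fibers of the Iitaka fibrations attached to the polarizations $L+kD^F$, where $k$ is large and $F$ attains the maximum.
\end{theorem}

Apart from \cite{DW}, the closest results on integral points are those of Santens \cite{San} for toric varieties with big polarizations, of Takloo-Bighash and Tschinkel \cite{TBT} and Chow \cite{Chow} for wonderful group compactifications, and of Chambert-Loir and Tschinkel \cite{CLT12} for vector groups. Rational points of bounded anticanonical height have been counted on certain spherical varieties of semisimple rank one \cite{BBDG} and, very recently, by Takloo-Bighash, Tanimoto, and Tschinkel \cite{TBTT} on compactifications of solvable groups, semisimple groups, and a class of spherical spaces with reductive stabilizers. The latter authors note that integral points require a separate analysis.

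Our proof first sums over the rational points of a torus quotient of $X^\circ$ and integrates over the adelic $\bN$-orbits. This division is also used for solvable groups in \cite{TT,TBTT}. It gives the main term, as well as an upper bound that controls the sum over the fibers. We then remove the integration by studying limits of counting measures. For some simple factors of $\bG$, we use Kloosterman sums. For the others, we use Ratner's theorem, whose application to counting goes back to Eskin, Mozes, and Shah \cite{EMS}; see also \cite{GO}. Concentration on subvarieties is ruled out by exchanging two primes of similar size, a device familiar from Bost--Connes systems \cite{Nes}. Unlike \cite{DW}, we obtain no rate of convergence.

\begin{remark}
Theorem~\ref{thm:main} fails for nonsplit groups. Let $k$ be a real quadratic field, $X=\mathrm R_{k/\Q}\PP^1$, $U=\mathrm R_{k/\Q}\A^1$, and $L=-K_X-D$. Then $a=b=1$. An integer $x\in\Oc_k$ with conjugate $x'$ has height $\max\{1,|x|\}\max\{1,|x'|\}$. The corresponding plane region has area $4B\log B+4B$ and perimeter $O(B)$. Hence the count has order $B\log B$ and is equidistributed in residue classes, so removing a thin set does not change its main term \cite[Thm.~3.6.2]{Ser}. The two geometric components of $D$ are real and meet in a rational point. The wording of the conjecture in \cite{DW} therefore needs a correction, such as requiring the components to be defined over $\Q$.

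The theorem also fails without (C). Let $X=\PP^2$ be the space of binary quadratic forms, $D$ the discriminant conic, and $L=\Oc(1)$. Again $a=b=1$, but there are $\gg B\log B$ forms of discriminant $1$, by Theorem~\ref{thm:main} for $\PP^1\times\PP^1$ and its diagonal. Here the integral points are thin. We leave open whether the conjecture holds for all split spherical varieties.
\end{remark}

\section{Spherical varieties}

From now on, $\Xc$ is admissible. We use that a spherical variety has finitely many $\bB$-orbits \cite{Bri86} and that a homogeneous space of $\bB$ has a rational point \cite[Thm.~15.11]{Bor}. We also use that rational points are Zariski dense in connected linear groups over $\Q$.

\subsection{The open Borel orbit}

By (C), we may choose $x_0\in X^\circ(\Q)$ whose stabilizer in $\bB$ is $\bT_0\bN_0$, with a subtorus $\bT_0\subset\bT$ and a subgroup $\bN_0\subset\bN$. Write $\bT=\bT_0\times\bS$. Then
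\[
 \bS\times\bN/\bN_0\to X^\circ,\qquad (s,n)\mapsto snx_0,
\]
is an isomorphism, and $\bN/\bN_0$ is an affine space. Let $\pi\colon X^\circ\to\bS$ be the projection. For every field $k\supset\Q$, the group $\bN(k)$ is transitive on the $k$-points of each fiber.

Let $r=\dim\bS$, and let $M$ and $\Lambda$ be the character and cocharacter lattices of $\bS$. Up to constants, the units on $X^\circ$ are the functions $\chi\circ\pi$ with $\chi\in M$; these are also the rational $\bB$-eigenfunctions. Let $D_i$, $i\in I$, be the prime divisors making up $X\setminus X^\circ$, and define $\rho_i\in\Lambda$ by $\langle\chi,\rho_i\rangle=\ord_{D_i}(\chi\circ\pi)$. We obtain an exact sequence
\begin{equation}\label{eq:pic}
 0\to M\to\Z^I\to\Pic X\to0.
\end{equation}
By Borel's fixed point theorem, the $D_i$ generate $\Eff(X)$.

\subsection{Invariant boundaries}

Write $D=\sum_{j\in J}D_j$ with $J\subset I$. For $A\subset J$, put
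\[
 Z_A=\bigcap_{j\in A}D_j,\qquad X_A=X\setminus\bigcup_{i\notin A}D_i,
\]
where $Z_\emptyset=X$.

\begin{lemma}\label{lem:strata}
Assume that $Z_A\ne\emptyset$. Then $Z_A$ is geometrically integral, and $Z_A\cap X_A$ has a rational point. The $\rho_j$, $j\in A$, are part of a basis of $\Lambda$. For a corresponding splitting $\bS=\Gm^A\times\bS_A$, the map $\pi$ extends to a smooth morphism
\[
 ((z_j)_{j\in A},\pi_A)\colon X_A\to\A^A\times\bS_A,
\]
with $\dv z_j=D_j$ on $X_A$.
\end{lemma}

\begin{proof}
We work over $\overline\Q$ and replace $\bG$ by a finite cover that linearizes all line bundles. Let $Z$ be a component of $Z_A$, and let $I_Z=\{i\mid Z\subset D_i\}\supset A$. As $Z$ is $\bG$-stable, complete reducibility shows that every very ample bundle has a $\bB$-eigensection that does not vanish identically on $Z$. Hence the $D_i$ with $i\notin I_Z$ generate $\Pic X$, and $M\to\Z^{I_Z}$ is surjective.

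A rational eigenfunction on $Z$ is a quotient of two eigensections of a high power of an ample bundle. These lift to eigensections on $X$. Therefore its weight lies in the kernel of $M\to\Z^{I_Z}$, and the group of such weights has rank at most $r-|I_Z|$. On the other hand, this rank drops by at most one when we pass from a smooth $\bB$-variety to a stable prime divisor, since eigenfunctions of order zero can be restricted. So the rank is at least $r-|A|$, and $I_Z=A$.

A second component $Z'$ would be disjoint from $Z$. Some eigensection would then vanish on $Z'$ but not on $Z$, contradicting $I_{Z'}=A=I_Z$. Thus $Z_A$ is geometrically integral. Its open $\bB$-orbit lies in $X_A$ and has a rational point.

The surjectivity of $M\to\Z^A$ gives the splitting and the extension of $\pi$. The extension is smooth because it is $\bS$-equivariant and because, at each point, those $z_j$ that vanish have independent differentials.
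\end{proof}

\subsection{Polarizations}\label{sec:pol}

The number $a$ is positive and rational. Let $I_E$ be the set of $i$ such that the class of $D_i$ lies in the smallest face containing the adjoint class. Choose a representative
\[
 E=\sum_{i\in I_E}e_iD_i\sim_\Q K_X+D+aL,\qquad e_i\in\Q_{>0},
\]
and put
\[
 X'=X\setminus|E|,\qquad I'=I\setminus I_E,\qquad A=I'\cap J,\qquad I_1=I'\setminus J.
\]
This fixes the meaning of $A$ for the rest of the article. By \eqref{eq:pic},
\begin{equation}\label{eq:b}
 b=\rk\Pic X'=\dim\Bigl\{u\in\R^{I'}\Bigm|\sum u_i\rho_i=0\Bigr\}.
\end{equation}
We shall prove Theorem~\ref{thm:main} under the weaker hypothesis
\begin{equation}\tag{$*$}\label{eq:star}
 Z_A\ne\emptyset.
\end{equation}
Adjoint rigidity means that $\Oc(X')=\Q$. In this case $E$ is $\bG$-stable, and the $\rho_i$ with $i\in I'$ generate $\Lambda_\R$ as a cone.

The section ring of $E$ is finitely generated \cite{Bri07}. Principalize the base ideal of a sufficiently divisible multiple of $E$, functorially and compatibly with $D$ \cite[Thm.~3.35]{Kol}. This gives a $\bG$-equivariant morphism $\zeta\colon\widetilde X\to X$ that resolves $\phi$ and is an isomorphism over $\bG\cdot X'$, such that $\widetilde X$ is smooth and $\widetilde D=\zeta^{-1}(D)_{\mathrm{red}}$ has strict normal crossings. For $t\in W^\bullet(\Q)$, let $X_t$ be the fiber of $\widetilde X\to W$. Let $D_t=\widetilde D\cap X_t$, and let $L_t$ and $\Uc_t$ be the pullbacks of $L$ and $\Uc$.

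\begin{lemma}\label{lem:fibers}
The fiber $\Xc_t$ is admissible for a suitable subgroup of $\bG$. It is adjoint rigid, with $a(\Xc_t)=a$ and $b(\Xc_t)=b$. It satisfies \eqref{eq:star} if $\Xc$ does. If $t\in W^\circ$, its open Borel orbit is $X_t^\circ=X^\circ\cap X_t$.
\end{lemma}

\begin{proof}
After conjugating $\bB$ by an element of $\bG(\Q)$, we may assume that $t\in W^\circ$. If $f\in\Oc(X')$ is a $\bB$-eigenfunction, then $\dv f+kE$ is effective for large $k$. Its components then have indices in $I_E$, so $f$ is a unit. Thus $\Oc(X')$ has no nonzero proper $\bB$-stable ideal, and the open subset $\operatorname{Spec}\Oc(X')$ of $W$ equals $W^\circ$. Consequently,
\begin{equation}\label{eq:bundle}
 X'=\bB\times^{\bB_t}X_t',\qquad X_t'=X'\cap X_t,
\end{equation}
and $\Oc(X_t')=\Q$ by flat base change along $\bB\to W^\circ$.

By generic smoothness and homogeneity, $X_t$ is smooth, $X_t^\circ$ is dense in it, and $D_t$ has strict normal crossings. Since $\Oc(X'_t)=\Q$, the fiber is geometrically integral. Its dimension is positive because $E$ is not big. The group $\bB_t$ is transitive on $X_t^\circ$ with connected stabilizers, so it is connected.

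Let $\bP\subset\bG$ be the stabilizer of $W^\circ$. The local structure theorem \cite{BLV} says that $\bP_t$ lies between a Levi subgroup of $\bP$ and its derived group. Hence $\bP_t$ is a connected reductive group with Borel subgroup $\bB_t$. It is split, as a maximal torus of $\bB_t$ embeds into $\bT$. So $X_t$ is a spherical $\bP_t$-variety satisfying (C).

We have $K_{\widetilde X}+\widetilde D=\zeta^*(K_X+D)+R$ with $R$ effective and exceptional. Therefore $K_{X_t}+D_t+aL_t$ is represented by $E_t=(\zeta^*E+R)|_{X_t}$, which is effective with support $X_t\setminus X_t'$. It is rigid because $\Oc(X_t')=\Q$. In particular, it is not big, and $a(\Xc_t)=a$.

By \eqref{eq:bundle}, the components of $X_t'\setminus X_t^\circ$ are the geometrically integral divisors $D_i\cap X_t'$ with $i\in I'$. Characters of $\bB_t$ extend to $\bB$, so units on $X_t^\circ$ extend to $X^\circ$. Hence $\Pic X_t'\cong\Pic X'$, and $b(\Xc_t)=b$.

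The geometric components of $E_t$ are $\bP_t$-stable by rigidity. Such divisors are determined by their valuations on eigenfunctions \cite[Cor.~1.8]{Kno}, so they are Galois invariant. This proves (S). Finally, under \eqref{eq:star}, the $\bB$-stable set $Z_A\cap X'$ is nonempty by Lemma~\ref{lem:strata}, and so it meets $X_t'$.
\end{proof}

\subsection{Height functions}

Let $\eta$ be an $\bN$-invariant volume form on $\bN/\bN_0$. Let $\omega$ be its product with the standard invariant form on $\bS$, viewed as a form on $X^\circ$. We represent $L$ by the divisor
\begin{equation}\label{eq:L}
 \sum_{i\in I}l_iD_i=\frac1a(E-D-\dv\omega),
\end{equation}
and write $l(u)=\sum l_iu_i$. With the corresponding rational section $1_L$, put $H_v=\norm{1_L}_v^{-1}$. The product $H=\prod_vH_v$ extends the height to $X^\circ(\A)$. Choose adelic metrics on the $\Oc(D_i)$ with $\norm{1_{D_i}}_v\le1$. Then $H_v\asymp\prod_i\norm{1_{D_i}}_v^{-l_i}$, with equality for almost all $v$.

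Fix a $\bG$-linearization of a multiple $kL$. For $g\in\bG(\Q_v)$ and a nonzero vector $w$ in the fiber of $kL$ at $x$, put $\kappa_v(g,x)=k^{-1}\log(\norm w_v/\norm{gw}_v)$. Then $\bG(\A)$ acts continuously on the locally compact space
\[
 \Yc=X(\R)\times U(\A_{\mathrm f})\times\R,\qquad
 g(x,h)=\Bigl(gx,\ h+\sum_v\kappa_v(g_v,x_v)\Bigr).
\]
For each $B$, the map $U(\Q)\to\Yc$ given by $x\mapsto(x,\log(H(x)/B))$ is $\bG(\Q)$-equivariant. As $1_L$ is an eigensection, there is $\chi_L\in X^*(\bB)_\Q$ with
\begin{equation}\label{eq:cocycle}
 \kappa_v(g,x)=\log H_v(gx)-\log H_v(x)+\log|\chi_L(g)|_v
\end{equation}
for $g\in\bB(\Q_v)$ and $x\in X^\circ(\Q_v)$.

Fix a large finite set $\Sigma_0$ of primes. We assume that outside $\Sigma_0$ the varieties, actions, forms, and product decompositions above have good reduction, and that the metrics and the sets $\Uc_p$ come from the resulting model.

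\section{The leading constants}

For $s\in\bS(\Q_v)$, let $\sigma_{v,s}$ be the measure $H_v^{-a}|\eta|_v$ on $\pi^{-1}(s)(\Q_v)$. The Tamagawa measures are averages of these. Except in Lemma~\ref{lem:local} and the definitions preceding it, we assume in this section that $\Xc$ is adjoint rigid and satisfies \eqref{eq:star}. By Lemma~\ref{lem:fibers}, this covers the fibers in Theorem~\ref{thm:main}.

\subsection{Non-archimedean Tamagawa measures}

For $p\notin\Sigma_0$ and $m\in\Z_{\ge0}^{I\setminus J}$, put
\[
 \Omega_p(m)=\{x\in\Uc_p\mid\norm{1_{D_i}(x)}_p=p^{-m_i}\text{ for all }i\notin J\}.
\]
This set is $\bB(\Z_p)$-stable. Its image under $\pi$ consists of the $s$ with $\ord_ps=\sum m_i\rho_i$. For all such $s$,
\[
 \sigma_{p,s}(\Omega_p(m))=g_p(m):=(1-1/p)^{-r}\int_{\Omega_p(m)}H_p^{-a}|\omega|_p.
\]
Call $m$ \emph{simple} if it is $0$ or a unit vector $\ee_i$ with $i\in I_1$. Let $\Omega_p$ be the union of the $\Omega_p(m)$ with $m$ simple. For $p\in\Sigma_0$, set $\Omega_p=\emptyset$.

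\begin{lemma}\label{lem:local}
Let $\delta>0$ be sufficiently small. For every $p$, the function $\prod_i\norm{1_{D_i}}_p^{-\delta}$ is locally integrable on $U(\Q_p)$ with respect to $H_p^{-a}|\omega|_p$. For $p\notin\Sigma_0$ and $i\in I_1$,
\[
 g_p(0)=1,\qquad g_p(\ee_i)=\frac1p+O(p^{-3/2}),\qquad
 \sum_{m\text{ not simple}}g_p(m)p^{\delta|m|}\ll p^{-1-\delta}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:L}, the measure has locally bounded density on $U(\Q_p)$. Integrability follows on a log resolution of $\sum D_i$.

For $p\notin\Sigma_0$, the measure on $\Uc_p$ is $\prod_{i\in I_E}\norm{1_{D_i}}_p^{e_i}$ times the measure defined by the model. Counting points on $X^\circ$ modulo $p$ gives $g_p(0)=1$. The Lang--Weil estimate and (S) give $g_p(\ee_i)=p^{-1-e_i}(1+O(p^{-1/2}))$, where $e_i=0$ for $i\in I_1$.

A point with $|m|\ge2$ reduces to the singular locus of $\sum D_i$ or meets its smooth locus with multiplicity at least two. Such points have measure $O(p^{-2})$. On the log resolution, a point with $|m|\ge k$ meets one of finitely many smooth divisors with multiplicity at least $k/d$, for a fixed $d$. Such points have measure $O(p^{-k/d})$. It remains to sum $p^{\delta k}\min\{p^{-2},p^{-k/d}\}$ over $k\ge2$.
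\end{proof}

Let $\Lambda_1\subset\Lambda$ be generated by the $\rho_i$ with $i\in I_1$, and let $\iota\colon\Lambda_1\otimes\Gm\to\bS$ be the induced map. For $s\in\bS(\Q)$, define
\begin{equation}\label{eq:taup}
 \tau_{s,p}=\Bigl(1-\frac1p\Bigr)^{|I_1|}\int_{\Lambda_1\otimes\Q_p^\times}\sigma_{p,s\iota(w)}\df^\times w,
\end{equation}
where $\Lambda_1\otimes\Z_p^\times$ has volume one. If $p\notin\Sigma_0$ and $s\in\bS(\Z_p)$, then $\tau_{s,p}(\Omega_p(m))$ is $(1-1/p)^{|I_1|}g_p(m)$ when $\sum m_i\rho_i\in\Lambda_1$, and $0$ otherwise. Hence, for $i\in I_1$,
\begin{equation}\label{eq:prob}
\begin{gathered}
 \tau_{s,p}(\Omega_p)=1+O(p^{-3/2}),\qquad
 \tau_{s,p}(\Uc_p\setminus\Omega_p)\ll p^{-1-\delta},\\
 \tau_{s,p}(\Omega_p(\ee_i))\sim1/p.
\end{gathered}
\end{equation}

\subsection{Archimedean Tamagawa measures}\label{sec:arch}

By \eqref{eq:L}, the measure $\prod_{j\in A}|z_j|\cdot H_\infty^{-a}|\omega|_\infty$ has a continuous positive density on $X_A(\R)$. We disintegrate it along the submersion in Lemma~\ref{lem:strata}, using Lebesgue measure on $\R^A$ and the standard Haar measure on $\bS_A(\R)$. This extends $\sigma_{\infty,s}$ to a vaguely continuous family of measures on $X_A(\R)$, indexed by $\R^A\times\bS_A(\R)$. For $s\in\bS(\Q)$ with component $s_A$ in $\bS_A$, put
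\[
 \tau_{s,\infty}=\int_{\bS_A(\R)^\circ}\sigma_{\infty,(0,s_Aw)}\df^\times w.
\]
This is the residue of $H_\infty^{-a}|\omega|_\infty$ along $Z_A$, restricted to a union of connected components of $(Z_A\cap X_A)(\R)$. It is nonzero by Lemma~\ref{lem:strata} and equivariance under $\bS_A(\R)$.

\subsection{Adelic Tamagawa measures}

By \eqref{eq:prob}, the product $\tau_s=\prod_v\tau_{s,v}$ is defined. It depends only on the class of $s$ in $\Pi=\bS(\Q)/\iota(\Lambda_1\otimes\Q_{>0})$. We set
\begin{equation}\label{eq:tau}
 \tau_\Xc=\sum_{s\in\Pi}\tau_s.
\end{equation}
We shall see that this is a Radon measure on $X(\R)\times U(\A_{\mathrm f})$. By the Borel--Cantelli lemma, almost every point satisfies
\begin{equation}\label{eq:typical}
 x_\infty\in X_A,\qquad x_p\in X^\circ\text{ for all }p,\qquad x_p\in\Omega_p\text{ for almost all }p.
\end{equation}

\begin{remark}
The variety $U'=U\cap X'$ has only constant units and a torsion-free Picard group if and only if $\Lambda_1=\Lambda$. In this case, $\Pi=\{\pm1\}^r$ and
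\[
 \tau_{s,p}=(1-1/p)^{\rk\Pic U'}H_p^{-a}|\omega|_p,
\]
while $\sum_s\tau_{s,\infty}$ is $2^{|A|}$ times the residue measure. Thus \eqref{eq:tau} is the measure used in \cite[\S3]{DW}, following \cite{CLT10,San}. In general, the sum also runs over the values of the units and over twists of the universal torsor of $U'$, in the manner of \cite{Sal,San}.
\end{remark}

\subsection{Effective cones}

Let $\mathcal P$ be the set of $u\in\R_{\ge0}^{I'}$ with $\sum u_i\rho_i=0$ and $l(u)=1$. It is compact because $L$ is big. By rigidity, it contains a point with positive coordinates, so it has dimension $b-1$. Define
\begin{equation}\label{eq:alpha}
 \alpha(\Xc)=\operatorname{vol}\mathcal P
 =\frac1{\#(\Pic X')_{\mathrm{tors}}\,(b-1)!}\int_{\Eff(X')^\vee}e^{-\langle L,u\rangle}\df u.
\end{equation}
The volume is the fiber measure for the map $\R^{I'}\to\Lambda_\R\times\R$, $u\mapsto(\sum u_i\rho_i,l(u))$, where $\Lambda$ has covolume one. The integral is normalized by the dual lattice of $\Pic X'$.

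\section{Counting}

Implied constants may depend on $\Xc$ and on fixed compact sets and test functions. Let $B\ge2$. For a group $\bM$, write $[\bM]=\bM(\A)/\bM(\Q)$; integrals over such quotients use the invariant probability measure.

\subsection{The first summation}

Consider the measures
\[
 \mu_B=\frac1{B^a(\log B)^{b-1}}\sum_{x\in X^\circ(\Q)}\delta_{(x,\log(H(x)/B))},\qquad
 \bar\mu_B=\int_{[\bN]}n_*\mu_B\df n
\]
on $\Yc$. Each rational fiber of $\pi$ is a quotient of unipotent groups, and these have Tamagawa number one. Unfolding and using \eqref{eq:cocycle}, we obtain
\begin{equation}\label{eq:unfold}
 \bar\mu_B(f)=(\log B)^{1-b}\sum_{s\in\bS(\Q)}\int_{\pi^{-1}(s)(\A)}f(x,h)e^{ah}\prod_v\df\sigma_{v,s}(x_v),
\end{equation}
where $h=\log(H(x)/B)$.

\subsection{Moving adjoint divisors: bounding the tail}

This subsection requires neither rigidity nor \eqref{eq:star}. Define
\[
 \Delta(x)=\prod_{i\notin A}\norm{1_{D_i}(x_\infty)}_\infty^{-1}
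 \prod_{p:\,x_p\notin\Omega_p}\ \prod_{i\in I}\norm{1_{D_i}(x_p)}_p^{-1}\in[1,\infty].
\]
It is finite precisely under the conditions \eqref{eq:typical}. Translation by an element of a fixed compact subset of $\bB(\A)$ changes $\Delta$ and $H$ by bounded factors.

\begin{prop}\label{prop:upper}
There is $\delta>0$ such that, for every compact $\Kc\subset\Yc$,
\[
 \int_\Kc\Delta^\delta\df\mu_B+\int_\Kc\Delta^\delta\df\bar\mu_B\ll1.
\]
\end{prop}

\begin{proof}
As $[\bN]$ is compact, it suffices to treat $\bar\mu_B$, after enlarging $\Kc$. Let $O$ be the product of $\prod_p\bS(\Z_p)$ with a compact neighborhood of $1$ in $\bS(\R)^\circ$. The sets $sO$ with $s\in\bS(\Q)$ are disjoint. Averaging \eqref{eq:unfold} over $O$, we are led to the measure
\begin{equation}\label{eq:majorant}
 \Delta^\delta\,H_\infty^{-a}|\omega|_\infty\prod_p(1-1/p)^{-r}H_p^{-a}|\omega|_p
\end{equation}
on those $x\in X^\circ(\A)$ whose finite part lies in a fixed compact subset of $U(\A_{\mathrm f})$. Put $u_i=-\sum_v\log\norm{1_{D_i}(x_v)}_v\ge0$. We must show that the region
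\begin{equation}\label{eq:region}
 \sum_{i\in I}u_i\rho_i=O(1),\qquad l(u)=\log B+O(1)
\end{equation}
has mass $O((\log B)^{b-1})$. The image of \eqref{eq:majorant} in $\R_{\ge0}^I$ is the convolution of its local images, which we now estimate.

Near a real point, choose coordinates $(z,w)$ in which the $z_j$ define the components of $D$ through the point. By Lemma~\ref{lem:strata}, a local equation $\Phi$ of $\sum_{i\notin J}D_i$ does not vanish identically on $z=0$. Weierstrass preparation gives $\int|\Phi|^{-2\delta}\df w\ll1$, uniformly in $z$, if $\delta$ is small. Moreover,
\[
 H_\infty^{-a}|\omega|_\infty\ll\prod_j|z_j|^{e_j-1}\df z\df w,
\]
where $e_j=0$ for $j\in A$ and $e_j>0$ otherwise. So $\prod_{i\notin A}\norm{1_{D_i}}_\infty^{-2\delta}$ has bounded integral when each $\log\norm{1_{D_j}}_\infty$, $j\in A$, is restricted to a unit interval. Therefore the real factor gives the unit cube at $u$ a mass $\ll\exp(-\delta\sum_{i\notin A}u_i)$.

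Each single prime contributes a finite measure by Lemma~\ref{lem:local}. The primes outside a suitable finite set together contribute $\sum_q\tilde g(q)\delta_{\log q}$, where $\tilde g$ is multiplicative in the tuple $q=(q_i)_{i\notin J}$. Its local coefficients are $g_p(m)$ for simple $m$ and $g_p(m)p^{\delta|m|}$ otherwise. Multiply the local generating series, in variables $T_i$, by $\prod_{i\in I_1}(1-T_i/p)$. By Lemma~\ref{lem:local}, the absolute values of the nonconstant coefficients then have sum $O(p^{-1-\delta})$. Hence $\tilde g$ is the Dirichlet convolution of an absolutely summable function with the function $\prod_{i\in I_1}q_i^{-1}$ on $\Z_{>0}^{I_1}$. The latter gives bounded mass to every unit cube in $\log q$.

Altogether, the mass of \eqref{eq:region} is bounded by a constant times the supremum, over $u'\in\R_{\ge0}^I$, of the number of $u\in\Z_{\ge0}^{I'}$ such that $u+u'$ satisfies \eqref{eq:region}. Since $L$ is big, it is equivalent to a combination of all the $D_i$ with positive coefficients. Thus $u_i\ll\log B$. Also, $L$ is nonzero in $(\Pic X')_\Q$, as the span of a proper face contains no interior point of $\Eff(X)$. By \eqref{eq:b}, the points $u$ therefore lie within bounded distance of an affine space of dimension $b-1$. The bound follows.
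\end{proof}

\begin{cor}\label{cor:tail}
We have $N_\Xc(B)\ll B^a(\log B)^{b-1}$. For every $\varepsilon>0$, there is a finite subset of $W^\bullet(\Q)$ such that the fibers over all other points together contribute at most $\varepsilon B^a(\log B)^{b-1}$ to $N_\Xc(B)$.
\end{cor}

\begin{proof}
Finitely many $\bG(\Q)$-translates of $X^\circ$ cover $X^\bullet$, and each is the open orbit of a Borel subgroup. So it suffices to consider $X^\circ(\Q)$, on which $H$ is bounded below by a positive constant. By dyadic summation, there are $O(R^{-\delta}B^a(\log B)^{b-1})$ integral points on $X^\circ$ with $H\le B$ and $\Delta\ge R$. As $\phi$ is given by sections of a multiple of $E$, the Weil height of $\phi(x)$ is $\ll\Delta(x)^{O(1)}$. Hence the points with $\Delta<R$ lie on finitely many fibers.
\end{proof}

\subsection{Rigid adjoint divisors: the remaining summations}

Until Section~\ref{sec:final}, assume that $\Xc$ is adjoint rigid and satisfies \eqref{eq:star}. Then every $D_i$ that meets $X^\bullet$ has $i\in I_1$. Moreover, $I_1\ne\emptyset$ by \eqref{eq:b} and Lemma~\ref{lem:strata}. Put
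\[
 \hat\tau=\alpha(\Xc)\,\tau_\Xc\otimes e^{ah}\df h.
\]

\begin{prop}\label{prop:average}
The measure $\hat\tau$ is Radon, and $\bar\mu_B\to\hat\tau$ vaguely.
\end{prop}

\begin{proof}
We first show that $\bar\mu_B(f)\to\hat\tau(f)$ for
\begin{equation}\label{eq:test}
 f=f_\Sigma\prod_{p\notin\Sigma}1_{\Omega_p},\qquad
 f_\Sigma\in C_c\Bigl(X_A(\R)\times\prod_{p\in\Sigma}X^\circ(\Q_p)\times\R\Bigr),
\end{equation}
where $\Sigma\supset\Sigma_0$ is finite. In \eqref{eq:unfold}, for $i\in I_1$, let $q_i$ be the product of the primes $p\notin\Sigma$ with $x_p\in\Omega_p(\ee_i)$. Then $s=s_0\prod_i\rho_i(q_i)$, where $s_0\in\bS(\Z[1/\Sigma])$ ranges over a finite set. The primes outside $\Sigma$ contribute
\[
 g(q)=\prod_{i\in I_1}\prod_{p\mid q_i}g_p(\ee_i).
\]
We set $g(q)=0$ unless $\prod q_i$ is squarefree and prime to $\Sigma$. Put $u_i=\log q_i$ for $i\in I_1$ and $u_j=-\log|z_j(s)|$ for $j\in A$. Then
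\begin{equation}\label{eq:linear}
 \sum_{i\in I'}u_i\rho_i=\log|s_A|-\log|s_0|\quad\text{in }\Lambda_\R.
\end{equation}
The function $H^*=H_\infty\prod_{j\in A}|z_j|^{l_j}$ is continuous and positive on $X_A(\R)$. Thus
\begin{equation}\label{eq:qsum}
 \bar\mu_B(f)=(\log B)^{1-b}\sum_{s_0}\sum_qg(q)\Psi(s,l(u)-\log B).
\end{equation}
Here $\Psi(s,h')$ is the integral of $f_\Sigma(x,h)e^{ah}$ against $\prod_{v\in\Sigma\cup\{\infty\}}\sigma_{v,s}$, with
\[
 h=h'+\log H^*(x_\infty)+\sum_{p\in\Sigma}\log H_p(x_p).
\]
By Section~\ref{sec:arch}, $\Psi$ is continuous with compact support on
\[
 \R^A\times\bS_A(\R)\times\prod_{p\in\Sigma}\bS(\Q_p)\times\R.
\]

As before, $g$ is the convolution of an absolutely summable function with $\prod q_i^{-1}$, both on tuples prime to $\Sigma$. Let $k$ be a modulus composed of primes in $\Sigma$. Sum $g(q)$ over a reduced class modulo $k$, with $\log q$ in a translate of a fixed box. By dominated convergence, as all coordinates of the translation tend to infinity, this sum tends to the volume of the box times $c_\Sigma\varphi(k)^{-|I_1|}$, where
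\begin{equation}\label{eq:csigma}
 c_\Sigma=\prod_{p\in\Sigma}\Bigl(1-\frac1p\Bigr)^{|I_1|}
 \prod_{p\notin\Sigma}\Bigl(1-\frac1p\Bigr)^{|I_1|}\Bigl(1+\sum_{i\in I_1}g_p(\ee_i)\Bigr).
\end{equation}
For arbitrary translates, the sum is bounded.

In \eqref{eq:qsum}, the vector $u$ stays within bounded distance of $(\log B)\mathcal P$. For small $\theta>0$, the terms with $\min_{i\in I'}u_i<\theta\log B$ therefore contribute $O(\theta)+o(1)$. For the other terms, $z_j(s)\to0$ uniformly. By the uniform continuity of $\Psi$, we may replace their sum by $c_\Sigma$ times an integral over $(u_i)_{i\in I_1}$ and over $\prod_{p\in\Sigma}(\Z_p^\times)^{I_1}$. The Haar probability measure of the latter group maps to that of $O_\Sigma=\prod_{p\in\Sigma}\Lambda_1\otimes\Z_p^\times$.

The $\rho_j$, $j\in A$, are part of a basis of $\Lambda$. So by \eqref{eq:linear} and \eqref{eq:alpha}, the set of remaining $u$ with given $\log|s_A|$ and given $h'=l(u)-\log B$ has fiber volume $(\alpha(\Xc)+O(\theta)+o(1))(\log B)^{b-1}$. Letting $B\to\infty$ and then $\theta\to0$, we obtain the limit
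\[
 \alpha(\Xc)c_\Sigma\sum_{s_0}\int_\R\int_{\bS_A(\R)^\circ}\int_{O_\Sigma}
 \Psi\bigl(0,\ s_{0,A}w,\ s_0\iota(w'),\ h'\bigr)\df^\times w'\df^\times w\df h'.
\]

Group the $s_0$ into cosets of $\iota(\Lambda_1\otimes\Z[1/\Sigma]_{>0}^\times)$. The sum over a coset and the integral over $O_\Sigma$ combine to the integrals in \eqref{eq:taup} for $p\in\Sigma$. For $p\notin\Sigma$, the factor in \eqref{eq:csigma} is $\tau_{s_0,p}(\Omega_p)$. The cosets correspond to the classes in $\Pi$ that meet $\bS(\Z[1/\Sigma])$. Every other class $s$ has $\ord_ps\notin\Lambda_1$, and hence $\tau_{s,p}(\Omega_p)=0$, for some $p\notin\Sigma$. So the limit is $\hat\tau(f)$.

Finally, every element of $C_c(\Yc)$ is a uniform limit, with supports in a fixed compact set, of continuous functions whose factor at almost every $p$ is $1_{\Uc_p}$. Multiplying such a function by a suitable cutoff equal to $1$ on $\{\Delta\le R\}$ gives a function of the form \eqref{eq:test}. By Proposition~\ref{prop:upper}, this changes its integral against $\bar\mu_B$ by $O(R^{-\delta})$. Since $\Delta$ is finite $\hat\tau$-almost everywhere, both claims follow by monotone convergence.
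\end{proof}

\subsection{Factors of rank one}

Let $\bH$ be the stabilizer of $x_0$ in $\bG$. It is connected by (C), because $\bH/(\bH\cap\bB)$ is open in $\bG/\bB$. Let $\mathfrak h^+\subset\operatorname{Lie}\bH$ be the span over $\overline\Q$ of the nilpotent elements. It is defined over $\Q$ and normalized by $\bH$. Let $\tG$ be the simply connected cover of the derived group of $\bG$. Let $\bG^+\subset\tG$ be the product of the simple factors to whose Lie algebras $\mathfrak h^+$ projects nontrivially.

Consider the adjoint group of the product of the other factors. By the Jordan decomposition, the image of $\bH$ in it has no nonzero nilpotent element in its Lie algebra. So this image is a torus, and it has an open orbit on the flag variety. Comparing dimensions shows that the adjoint group is $\mathrm{PGL}_2^{\Rc}$ for a set $\Rc$ of simple roots, and that the torus is maximal. Over $\overline\Q$, we obtain an equivariant map
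\[
 (y_\beta^+,y_\beta^-)_{\beta\in\Rc}\colon X^\bullet\to(\PP^1\times\PP^1\setminus\text{diagonal})^{\Rc}.
\]
Its fibers are connected, being orbits of Levi subgroups. Choose coordinates in which $n\in\bN$ acts on the $\beta$-th factor as translation by $n_\beta$. The closures $D_\beta^\pm$ of $\{y_\beta^\pm=\infty\}$ are distinct $\bB$-stable prime divisors. By (S), they are defined over $\Q$, and hence so are the $y_\beta^\pm$.

Every $\bG$-stable prime divisor maps dominantly to $\PP^1$ under $y_\beta^\pm$. Thus the polar divisor of $y_\beta^\pm$ on $X$ is $D_\beta^\pm$. The difference $f_\beta=y_\beta^+-y_\beta^-$ is a unit on $X^\circ$, so it factors through $\pi$. Its divisor on $X^\bullet$ is $-D_\beta^+-D_\beta^-$.

\begin{lemma}\label{lem:kloosterman}
Let $\psi$ be the standard character of $\A/\Q$, and let $0\ne\xi\in\Q^\Rc$. Then, vaguely,
\[
 \int_{[\bN]}\psi\Bigl(\sum_{\beta\in\Rc}\xi_\beta n_\beta\Bigr)\,n_*\mu_B\df n\to0.
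\]
\end{lemma}

\begin{proof}
The absolute value of this measure is at most $\bar\mu_B$. So it suffices to test against functions \eqref{eq:test} with $\Sigma$ large. Unfolding inserts the factor $\psi(\sum\xi_\beta y_\beta^+(x))$ into \eqref{eq:unfold}. In each term we may replace any $y_\beta^+$ by $y_\beta^-$, as $f_\beta(s)\in\Q$. Fix $\beta$ with $\xi_\beta\ne0$, and let $q^\pm$ be the entries of $q$ that belong to $D_\beta^\pm$. By the symmetry just noted, it suffices to treat the terms with $q^+\le q^-$.

The $y_{\beta'}^+$ are regular on $X_A$, so the new factors at $\Sigma\cup\{\infty\}$ only change $\Psi$ in \eqref{eq:qsum}. For $p\notin\Sigma$, the value $y_\beta^+(x_p)$ is integral unless $p\mid q^+$. In the latter case it is congruent to $f_\beta(s)$ modulo $\Z_p$. Now $q^+q^-f_\beta(s)$ is independent of $q^\pm$ and is a unit at the primes dividing $q^+$. The primes outside $\Sigma$ thus contribute
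\[
 \exp\bigl(2\pi\mathrm i\,c\,\overline{q^-}/q^+\bigr),\qquad\gcd(c,q^+)=1,
\]
where the bar denotes the inverse modulo $q^+$ and $c$ does not depend on $q^-$. The analogous factors for $\beta'\ne\beta$ do not depend on $q^-$ at all.

As in Proposition~\ref{prop:average}, we may assume that $q^+\ge B^\theta$. Fix all variables except $q^-$, and divide its range into classes modulo a fixed $k$ composed of primes in $\Sigma$ and into intervals of small fixed logarithmic length. Up to an arbitrarily small total error, we may take $\Psi$ to be constant on each piece. Each interval lies in some $[Q,2Q]$ with $Q\ge q^+$.

Let $q^*$ be $q$ with $q^-$ replaced by $1$, and write $q^-g(q)=g(q^*)\sum_{d\mid q^-}w(d)$. The multiplicative function $w$ is bounded at $p$ and $p^2$ and vanishes at higher prime powers. It satisfies $w(p)\ll p^{-1/2}$ unless $p\in\Sigma$ or $p$ divides an entry of $q^*$. As all $q_i$ are $B^{O(1)}$, we have $\sum_d|w(d)|d^{-2/3}\ll B^\varepsilon$.

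We keep the condition $\gcd(q^-,kq^+)=1$. Weil's bound and completion \cite[Cor.~11.12, \S12.2]{IK} show that the above exponential, summed over an arithmetic progression with $V$ terms and difference prime to $q^+$, is $O(V/q^++(q^+)^{1/2+\varepsilon})$. By partial summation, its sum over the multiples of $d$ in our piece, with weight $1/q^-$, is
\[
 \ll\min\{d^{-1},(q^+)^{-1/2}B^\varepsilon\}\le d^{-2/3}B^{\varepsilon-\theta/6}.
\]
Each piece therefore contributes $O(g(q^*)B^{2\varepsilon-\theta/6})$. The remaining summations cost only a power of $\log B$.
\end{proof}

\subsection{Removing the average}

By Proposition~\ref{prop:upper}, every sequence $B\to\infty$ has a subsequence along which $\mu_B$ converges vaguely. Let $\mu$ be such a limit. Proposition~\ref{prop:average} and dominated convergence give
\begin{equation}\label{eq:constantterm}
 \int_{[\bN]}n_*\mu\df n=\hat\tau.
\end{equation}
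In particular, an $\bN(\A)$-stable Borel set that is $\hat\tau$-null is also $\mu$-null. So for $\mu$-almost every point, $x_p\in X^\circ$ for all $p$.

\begin{lemma}\label{lem:invariant}
The measure $\mu$ is $\bG(\Q)$-invariant.
\end{lemma}

\begin{proof}
Call a subset of $U(\Q)$ \emph{negligible} if its counting measures, normalized like $\mu_B$, tend vaguely to zero. This property is preserved by finite unions and by $\bG(\Q)$. It suffices to show that $O(\Q)$ is negligible for every $\bB$-orbit $O\subset X^\bullet\setminus X^\circ$ with a rational point. We use descending induction on $\dim O$.

The closure of $O$ is not $\bG$-stable. So there is a parabolic subgroup $\bP\supset\bB$ with $\bP/\bB\cong\PP^1$ and $\dim\bP O=\dim O+1$. Let $O'$ be the open $\bB$-orbit in $\bP O$. Finitely many $\bP(\Q)$-translates of $O'$ cover $\bP O$, so we are done unless $O'=X^\circ$.

In that case, the stabilizers of $\bP$ on $\bP O$ are connected, by the argument used for $\bH$. For $x\in O(\Q)$, the groups $\bP_x$ and $\bB_x$ have the same dimension, so $\bP_x\subset\bB$. This gives a $\bP$-equivariant map $y\colon\bP O\to\bP/\bB=\PP^1$ with $O=y^{-1}(\infty)$. The elements of $\bP$ that send $\infty$ to $0$ form a coset of $\bB$, and $y^{-1}(0)$ meets $X^\circ$. Hence finitely many $\bP(\Q)$-translates of $y^{-1}(0)\cap X^\circ$ cover $O$.

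Any limit of the counting measures of $y^{-1}(0)\cap X^\circ$ is dominated by a limit of $\mu_B$. It is therefore concentrated on points with $x_p\in X^\circ$ and $y(x_p)=0$ for all $p$. These lie in the $\bN(\A)$-stable set where $y(x_p)\in\Z_p$ for almost all $p$, and it remains to show that this set is $\hat\tau$-null.

The function $y$ has a pole along $\overline O=D_i$, and $i\in I_1$. For large $p$, it is nonintegral on the $\bB(\Z_p)$-stable part of $\Omega_p(\ee_i)$ that reduces into $O$. As in \eqref{eq:prob}, this part has $\tau_{s,p}$-measure $\sim1/p$. The Borel--Cantelli lemma for each product measure $\tau_s$ completes the proof.
\end{proof}

Let $\bC$ be the connected center of $\bG$.

\begin{lemma}\label{lem:nonconcentration}
Let $p$ be a prime, and let $Y\subsetneq X$ be a closed $\bC$-stable subvariety defined over $\Q$. Then $\mu(\{x_p\in Y\})=0$.
\end{lemma}

\begin{proof}
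Otherwise, choose a counterexample $Y$ of minimal dimension that is irreducible over $\Q$. Let $\bG_Y\supset\bC$ be its stabilizer. By minimality, the condition that $x_p$ lies on two distinct $\bG(\Q)$-translates of $Y$ defines a $\mu$-null set. We claim that $\bB\cap\bG_Y$ maps onto $\bT$.

If not, some character $\chi\ne0$ of $\bT$ is trivial on its image. There are then $i\in I_1$ and $\lambda\in\rho_i+X_*(\bT_0)$ with $\langle\chi,\lambda\rangle\ne0$. Indeed, otherwise $\chi$ would lie in $M$ and define a unit on $X^\bullet$. Units on $\bG$ are multiples of characters, so $\chi$ would extend to $\bG$. Being trivial on $\bC$, it would vanish.

Let $\mu'$ be the restriction of $\mu$ to $\{x_p\in\bN(\Q)Y\}$, and let $\bar\mu'=\int_{[\bN]}n_*\mu'\df n$. This is a nonzero $\bN(\A)$-invariant measure with $\bar\mu'\le\hat\tau$. Divide the large primes into disjoint pairs $(\ell,\ell')$ of consecutive primes, and put $\gamma=\lambda(\ell/\ell')\in\bT(\Q)$. The values $\chi(\gamma)$ are distinct. So the measures $\gamma_*\mu'$ are restrictions of $\mu$ to sets that are disjoint up to null sets. As $\gamma$ normalizes $\bN(\Q)$, equation \eqref{eq:constantterm} gives
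\begin{equation}\label{eq:wandering}
 \sum_{(\ell,\ell')}\gamma_*\bar\mu'\le\hat\tau.
\end{equation}

Choose a compact product set $\Kc\subset\Yc$ with $\bar\mu'(\Kc)>0$ whose factor at every large prime $\ell$ is $\Uc_\ell$. Let $\Kc_{\ell,\ell'}$ be its subset where $x_\ell\in\Omega_\ell(0)$ and $x_{\ell'}\in\Omega_{\ell'}(\ee_i)$. By \eqref{eq:prob} and the Borel--Cantelli lemma, $\hat\tau$-almost every point of $\Kc$ lies in infinitely many of these sets. Hence $\sum\bar\mu'(\Kc_{\ell,\ell'})=\infty$. This contradicts \eqref{eq:wandering} once we find a fixed compact set $\Kc'$ with
\begin{equation}\label{eq:exchange}
 \bar\mu'(\gamma^{-1}\Kc')\gg\bar\mu'(\Kc_{\ell,\ell'}).
\end{equation}

Where $x_\ell,x_{\ell'}\in X^\circ$, an orbit of $\bN(\Q_\ell\times\Q_{\ell'})$ is specified by $\pi(x_\ell)$, $\pi(x_{\ell'})$, the other components of $x$, and $h-\log H_\ell(x_\ell)-\log H_{\ell'}(x_{\ell'})$. The conditional measures of $\bar\mu'$ on these orbits are invariant, so they are multiples of $|\eta|_\ell|\eta|_{\ell'}$. It suffices to prove \eqref{eq:exchange} for this volume on each orbit $O$ that meets $\Kc_{\ell,\ell'}$.

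The volume of $O\cap\Kc_{\ell,\ell'}$ is at most $g_{\ell'}(\ee_i)\ell'^{\,al_i}$. On $\gamma O$, we have $\ord_\ell\pi(x_\ell)=\rho_i$ and $\ord_{\ell'}\pi(x_{\ell'})=0$. So the part of $\gamma O$ with $x_\ell\in\Omega_\ell(\ee_i)$ and $x_{\ell'}\in\Omega_{\ell'}(0)$ has volume $g_\ell(\ee_i)\ell^{al_i}$. These two quantities are comparable, as $\ell\asymp\ell'$. For any fixed character $\chi'$, we also have $|\chi'(\gamma)|_\ell|\chi'(\gamma)|_{\ell'}\asymp1$. Thus $\gamma\colon O\to\gamma O$ changes volumes by a bounded factor. At all other places, $\gamma$ lies in a fixed compact adelic set. Together with \eqref{eq:cocycle}, this shows that $h=l_i\log(\ell/\ell')+O(1)$ on the given part of $\gamma O$. This part therefore lies in a fixed compact set $\Kc'$. We have proved \eqref{eq:exchange}, and with it the claim.

By Lemma~\ref{lem:invariant}, the claim applies to all $\bG(\Q)$-translates of $Y$. So $\bG_Y$ contains a maximal torus of every Borel subgroup defined over $\Q$. Fix a maximal torus $\bT'\subset\bG_Y$. Over $\overline\Q$, the $\bG_Y$-orbits of the finitely many $\bT'$-fixed points of $\bG/\bB$ then contain all rational points. One of these orbits is therefore open. This means that $\operatorname{Lie}\bG_Y+\operatorname{Lie}\bB'=\operatorname{Lie}\bG$ for a Borel subgroup $\bB'\supset\bT'$. Decomposing into root spaces, we see that $\bG_Y$ contains the Borel subgroup opposite to $\bB'$.

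Thus $\bG_Y$ is a parabolic $\Q$-subgroup, and some $\bG(\Q)$-translate of $Y$ is $\bB$-stable. This translate misses $X^\circ$, so it defines a $\mu$-null set, a contradiction.
\end{proof}

We use the measure classification of Ratner \cite{Rat} and Margulis--Tomanov \cite{MT} in the following form \cite[Thm.~2]{Tom}. Let $\Gamma\subset\tG(\R\times\Q_p)$ be an $\{\infty,p\}$-arithmetic lattice. Let $V$ be a subgroup generated by unipotent one-parameter subgroups, and let $\nu$ be a $V$-invariant ergodic probability measure on $\tG(\R\times\Q_p)/\Gamma$. Then there are a $\Q$-subgroup $\bM\subset\tG$, a subgroup $M'$ of finite index in $\bM(\R\times\Q_p)$, and an element $g$ such that $V\subset gM'g^{-1}$ and such that $\nu$ is $gM'g^{-1}$-invariant and carried by $gM'\Gamma/\Gamma$.

\begin{lemma}\label{lem:ratner}
The measure $\mu$ is $\bG^+(\A)$-invariant.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:invariant}, we can form the measure
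\[
 \hat\mu=\int_{[\tG]}\delta_g\otimes g_*\mu\df g
\]
on $[\tG]\times\Yc$. It is invariant under the diagonal action of $\tG(\A)$. We first check that its image $\tau'$ on $\Yc$ is Radon.

Let $\widetilde\bT\subset\tG$ be the preimage of $\bT$. Since $E-D$ is $\bG$-stable, \eqref{eq:L} shows that $1_L^a\otimes\omega$ is $\tG$-invariant. Hence so is the measure $H_\infty^{-a}|\omega|_\infty e^{ah}\df h$. The group $\widetilde\bT(\R)^\circ$ multiplies each $z_j$ by a constant and preserves connected components. It therefore preserves the residue measures $\tau_{s,\infty}\otimes e^{ah}\df h$, and so it preserves $\hat\tau$. Now cover $[\tG]$ by a Siegel set. Its elements are products $k\gamma n$, with $k$ in a maximal compact subgroup, $\gamma\in\widetilde\bT(\R)^\circ$, and $n$ in a fundamental domain for $[\bN]$. By \eqref{eq:constantterm}, the integral of $(k\gamma n)_*\mu$ over $n$ is $k_*\hat\tau$. As the Siegel set has finite volume, $\tau'$ is Radon.

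Choose $p$ such that $\mathfrak h^+\otimes\Q_p$ is spanned by nilpotent elements over $\Q_p$; any prime that splits completely in a suitable number field will do. Disintegrate $\hat\mu=\int\nu_{\hat x}\otimes\delta_{\hat x}\df\tau'(\hat x)$, with probability measures $\nu_{\hat x}$ on $[\tG]$. For each $g\in\tG(\Q_p)$, we have $\nu_{g\hat x}=g_*\nu_{\hat x}$ almost everywhere. An almost everywhere equivariant Borel map can be made equivariant on an invariant conull set \cite[Prop.~B.5]{Zim}, and we do so.

For almost every $\hat x=(x,h)$, we have $x_p=g'x_0$ with $g'\in\bG(\Q_p)$. Let $V_x\subset\tG(\Q_p)$ be generated by the exponentials of the nilpotent elements of $\operatorname{Ad}(g')(\mathfrak h^+\otimes\Q_p)$. This group fixes $x_p$ and acts trivially on the fiber of $L$ there. So it fixes $\hat x$, and hence it preserves $\nu_{\hat x}$.

For a $\Q$-subgroup $\bM\not\supset\bG^+$ of $\tG$, put
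\[
 Y_\bM=\{gx_0\mid\operatorname{Ad}(g)\mathfrak h^+\subset\operatorname{Lie}\bM\}.
\]
This is a closed $\bC$-stable $\Q$-subvariety of $X^\bullet$. It is proper, because the conjugates of $\mathfrak h^+$ span $\operatorname{Lie}\bG^+$. There are only countably many $\bM$. By Lemma~\ref{lem:nonconcentration}, for $\hat\mu$-almost every $(g,\hat x)$, the point $g_p^{-1}x_p$ lies on no $Y_\bM$.

Let $K$ be a compact open subgroup of the adelic points of $\tG$ away from $\infty$ and $p$. By strong approximation, $K\backslash[\tG]=\tG(\R\times\Q_p)/\Gamma$ for an arithmetic lattice $\Gamma$. Decompose the image of $\nu_{\hat x}$ in this space into $V_x$-ergodic components. A component whose group $\bM$ does not contain $\bG^+$ is carried by points $g\Gamma$ with $g_p^{-1}x_p\in Y_\bM$. So almost every component has $\bM\supset\bG^+$. It is then invariant under the connected group $\bG^+(\R)$, which has no proper subgroup of finite index. Shrinking $K$, we find that almost every $\nu_{\hat x}$ is $\bG^+(\R)$-invariant.

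For $f\in C_c(\Yc)$, the continuous function $g\mapsto g_*\mu(f)$ is the density of the measure $\int f(\hat x)\nu_{\hat x}\df\tau'(\hat x)$. It is therefore left invariant under $\bG^+(\R)$. Hence $\mu$ is invariant under $\bG^+(\R)\bG^+(\Q)$, which is dense in $\bG^+(\A)$.
\end{proof}

\begin{prop}\label{prop:equi}
We have $\mu_B\to\hat\tau$ vaguely.
\end{prop}

\begin{proof}
Let $\mu$ be a limit as above, and let $f\in C_c(\Yc)$. The group $\bN$ is the product of a maximal unipotent subgroup of $\bG^+$ and $\mathbb G_{\mathrm a}^\Rc$. By Lemma~\ref{lem:ratner}, the continuous function $n\mapsto n_*\mu(f)$ on $[\bN]$ factors through $(\A/\Q)^\Rc$. Its nonconstant Fourier coefficients vanish by Lemma~\ref{lem:kloosterman}. So it is constant, and \eqref{eq:constantterm} gives $\mu(f)=\hat\tau(f)$.
\end{proof}

\subsection{The asymptotic formula}\label{sec:final}

We now drop the assumption of rigidity. Together with Lemma~\ref{lem:fibers}, the following statement contains Theorem~\ref{thm:main}.

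\begin{prop}\label{prop:final}
Let $\Xc$ be admissible and satisfy \eqref{eq:star}. For every continuous function $f$ on $X(\R)\times\Uc$,
\[
 \frac1{B^a(\log B)^{b-1}}\sum_{\substack{x\in X^\bullet(\Q)\cap\Uc\\H(x)\le B}}f(x)
 \longrightarrow c(\Xc,f):=\sum_{t\in W^\bullet(\Q)}\frac{\alpha(\Xc_t)}a\int_{X_t(\R)\times\Uc_t}f\df\tau_{\Xc_t}.
\]
The series converges absolutely, and its term indexed by $t$ is the corresponding limit for $X^\bullet\cap X_t$. For $f=1$, this term is positive if and only if $X^\bullet\cap X_t$ contains an integral point.
\end{prop}

\begin{proof}
Fix $t$. After conjugating $\bB$, we may assume that $t\in W^\circ$. By Lemma~\ref{lem:fibers}, Proposition~\ref{prop:equi} applies to $\Xc_t$. We use it in the range $-R\le h\le0$. The range $h<-R$ contributes $O(e^{-aR})$ by Corollary~\ref{cor:tail}. As $\int_{-\infty}^0e^{ah}\df h=1/a$, we obtain the stated limit for the points on $X_t^\circ$.

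Next, we show that the other points of $X^\bullet\cap X_t$ do not contribute. This variety is homogeneous under the identity component of the stabilizer $\bG_t$. So it is covered by finitely many sets $\gamma X_t^\circ$, where the $\gamma$ are rational points of that group. Translation by $\gamma^{-1}$ changes heights by a bounded factor and preserves compactness of adelic sets. By Proposition~\ref{prop:equi}, it therefore suffices to show that the closed set $\{x_p\notin\gamma^{-1}X_t^\circ\}$ is $\tau_{\Xc_t}$-null for some $p$.

The element $\gamma$ preserves $D_t$ and the rigid divisor $E_t$, and hence their complement $U_t'$. Using the notation of Section~3 for $\Xc_t$, the units on $U_t'$ define an equivariant map $U_t'\to\bS/\operatorname{im}\iota$, whose fibers are permuted by $\gamma$. By homogeneity, $X_t^\circ$ is dense in every fiber, and so the same holds for $\gamma^{-1}X_t^\circ$. By \eqref{eq:taup}, each $\tau_{s,p}$ is absolutely continuous on one of these fibers. This proves the assertion.

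If $X^\bullet\cap X_t$ contains an integral point $x$, we may choose $\bB$ with $x\in X^\circ$. Let $s$ be the image of $x$ in the torus attached to $\Xc_t$. Then $x$ lies in the support of every $\tau_{s,p}$, and $\tau_{s,\infty}\ne0$. By \eqref{eq:prob}, the term indexed by $t$ is positive for $f=1$. The converse is clear.

Finally, by Corollary~\ref{cor:tail}, the fibers outside a suitable finite set contribute at most $\varepsilon\sup|f|$ to the left-hand side, uniformly in $B$. By Fatou's lemma, the same bound holds for the sum of the absolute values of their limits. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
The open sets $U_F(\R)$ cover $X(\R)$. Choose a partition of unity by functions $f_F\in C_c(U_F(\R))$. Metrize $\Oc(D^F)$ so that its canonical section has norm one on the support of $f_F$ and on every $\Uc_p$. Let $\Xc_F$ be $\Xc$ with $L$ replaced by the big class $L+kD^F$. The heights of $\Xc_F$ and $\Xc$ agree at all integral points with $f_F\ne0$.

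If $a_F=0$, then $a(\Xc_F)\to0$ as $k\to\infty$. By Corollary~\ref{cor:tail}, the count weighted by $f_F$ is $O(B^\varepsilon)$.

Let $a_F>0$. Choose an effective $\bB$-stable representative of $(K_X+D+a_FL)|_{U_F}$ with maximal support. For large $k$, it extends to an effective representative of $K_X+D+a_F(L+kD^F)$ that contains every component of $D^F$. Conversely, every effective representative on $X$ restricts to one on $U_F$. Hence $a(\Xc_F)=a_F$ and $b(\Xc_F)=b_F$, and the set $A$ attached to $\Xc_F$ is contained in $F$. So $\Xc_F$ satisfies \eqref{eq:star}. Proposition~\ref{prop:final} now gives the asymptotic formula with
\begin{equation}\label{eq:faces}
 c=\sum_{(a_F,b_F)=(a^*,b^*)}c(\Xc_F,f_F).
\end{equation}

To see that $c>0$, take $F$ attaining the maximum. As there is an integral point on $X^\bullet$, the limit measure of $\Xc_F$ is nonzero. Its real marginal is carried by $U_F(\R)$, and its null sets do not depend on the metric. So some $f\in C_c(U_F(\R))$ with $0\le f\le1$ has positive integral. Adapting the metric on $\Oc(D^F)$ to $f$ in place of $f_F$, we obtain $c\ge c(\Xc_F,f)>0$.
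\end{proof}

\end{document}
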